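\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\I{{\mathbb I}}
\def\Cl{{\mathcal C}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{\centering\large\bf
On the critical density and the finite clusters\\
of one-dimensional $1/|x-y|^2$ percolation}

\begin{abstract}\noindent
Consider independent percolation on $\Z$ in which an edge of length $n$ is
open with probability $p_n\sim\beta/n^2$, and let $M$ be the density of the
infinite cluster. We prove the conjecture of Imbrie and Newman that
$\beta M^2=1$ at the percolation threshold. We also show that, whenever
$M>0$, the truncated two-point function decays with exponent
$\min\{2(\beta M^2-1),2\}$. For $\beta M^2>2$ we find its exact asymptotics,
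which are governed by a single big jump.
\\[2mm]
{\it Keywords}: long-range percolation, discontinuous phase transition,
intermediate phase, truncated two-point function, heavy tails,
single big jump.

{\it AMS subject classification}: 60K35, 82B43, 60F10
\end{abstract}

\section{Introduction}

Let $p_1,p_2,\ldots$ be numbers in $(0,1)$ such that
\[
n^2p_n\to\beta\in(0,\infty)\quad\mbox{as }n\to\infty.
\]
A pair $e=\{y,z\}$ of distinct integers is an {\it edge} of length
$|e|=|y-z|$. It is {\it open} with probability $p_{|e|}$, independently of
the other edges. The {\it cluster} $\Cl(x)$ is the component of $x$ in the
graph of open edges; this graph is a.s.\ locally finite. Put
\[
M:=\P\{|\Cl(0)|=\infty\},\qquad \kappa:=\beta M^2,
\]
and define the {\it truncated two-point function} by
\[
\tau(x):=\P\{E_x\},\qquad E_x:=\{x\in\Cl(0),\ |\Cl(0)|<\infty\}.
\]

Newman and Schulman (1986) showed that $M>0$ if $\beta>1$ and $p_1$ is close
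to $1$. Aizenman and Newman (1986) proved that
\begin{equation}\label{AN}
M>0\quad\mbox{implies}\quad\kappa\ge1,
\end{equation}
so that $M$ jumps at the percolation threshold. This is the percolation
form of an effect predicted for the $1/|x-y|^2$ Ising chain by Thouless
(1969) and by Anderson et al.\ (1970). Imbrie and Newman (1988) then found
that, for $M>0$, the decay exponent of $\tau$ is at most
\begin{equation}\label{IN}
\min\{2(\kappa-1),\,2\}.
\end{equation}
They conjectured that $\kappa=1$ at the threshold, and their work left open
whether the bound \eqref{IN} is always attained.

We answer both questions affirmatively. In Section \ref{sec:giant} we show
that almost all of the infinite cluster within a long interval is connected
inside that interval---see Theorem \ref{thm:giant}. From this we deduce in
Section \ref{sec:threshold} that $\kappa=1$ at the threshold---see Theorem
\ref{thm:threshold}. In Section \ref{sec:finite} we determine the exponents
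for $\tau$ and for the size of a finite cluster (Theorem \ref{thm:finite})
and describe when $E_x$ is caused by one long edge (Theorem
\ref{thm:jump}). Section \ref{sec:family} applies these results to the usual
one-parameter family. Earlier work is discussed after the statements of the
theorems. Only independent percolation is treated; we make no claim about
the Ising and Potts chains.

Part of our argument parallels the method by which Korshunov (2018) studies the
maximum of a heavy-tailed L\'evy process. There the big jumps are split off
from an independent remainder, the remainder is bounded exponentially, and
the contribution of several big jumps is shown to be negligible. Here the
jumps are the edges longer than a level $\rho\ge1$. The components of the
remainder, that is, of the graph of open edges of length at most $\rho$, are
called {\it pieces}, and $\Cl^\rho(x)$ is the piece of $x$. Given
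$\Cl^\rho(0)=A$, no longer open edge touches $A$ with probability at least
$e^{-C|A|/\rho}$. Hence, for every family ${\mathcal A}$ of sets with at most
$n$ elements each,
\begin{equation}\label{split}
\P\{\Cl^\rho(0)\in{\mathcal A}\}\le e^{Cn/\rho}\,\P\{\Cl(0)\in{\mathcal A}\}.
\end{equation}
This inequality starts the argument of Section \ref{sec:giant}, and the whole
scheme is carried out in Section \ref{sec:finite}.

Throughout, intervals are sets of integers, and the length of an interval is
its cardinality. A {\it cluster of an interval} $I$ is a component of the
graph of open edges with both ends in $I$; the one containing $x$ is
$\Cl_I(x)$. Positive constants $c$, $C$ may change from line to line. We use
Harris' inequality, by which two increasing (or two decreasing) events are
positively correlated. We also use the mass transport identity
$\sum_z\E f(0,z)=\sum_z\E f(z,0)$, valid for $f\ge0$ if $\E f(y,z)$ depends
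on $z-y$ only. If $M>0$, there is a.s.\ exactly one infinite cluster
$\Cl_\infty$---see Aizenman et al.\ (1987). By the ergodic theorem, a.s.,
\begin{equation}\label{erg}
|\Cl_\infty\cap H|=M|H|+o(L)\quad
\mbox{uniformly over intervals }H\subset[-L,L].
\end{equation}

\section{Asymptotics for clusters of an interval}\label{sec:giant}

Uniqueness of $\Cl_\infty$ does not say how far one must travel to connect
two of its vertices. The following theorem says that, for most vertices of an
interval, one need not leave the interval.

\begin{Theorem}\label{thm:giant}
Let $M>0$ and $I=[-L,L]$. Then
\begin{equation}\label{giant}
\E\bigl\{|(\Cl_\infty\cap I)\setminus\Cl_I(0)|;\ 0\in\Cl_\infty\bigr\}=o(L)
\quad\mbox{as }L\to\infty.
\end{equation}
Further, for every $\varepsilon>0$, the probability that some cluster of an
interval $H$ contains all but at most $\varepsilon|H|$ vertices of
$\Cl_\infty\cap H$ tends to $1$ as $|H|\to\infty$.
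\end{Theorem}

For edge probabilities in $\Z^d$ with decay exponent strictly between $d$ and
$2d$, large clusters of boxes were constructed by Berger (2002) and Biskup
(2004). In that range two dense sets of comparable size and distance are
joined by an edge with probability tending to one, which fails for
$p_n\sim\beta/n^2$. For this decay, Newman and Schulman (1986) and
Duminil-Copin et al.\ (2024) construct large clusters when $p_1$ is close to
$1$. Theorem \ref{thm:giant} needs no increase of the parameters, so it also
holds at the threshold.

The proof has three steps: the infinite cluster crosses an interval by short
edges, two large clusters rarely pass over each other, and a crossing cluster
is large. We assume $M>0$ for the rest of this section.

Call $x$ {\it $(L,\rho)$-spanning} if open edges of length at most $\rho$
inside $[x-L,x+L]$ connect $x$ both to a vertex $\ge x+L-\rho$ and to a
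vertex $\le x-L+\rho$.

\begin{Lemma}\label{l:span}
For every $\eta\in(0,1)$,
\[
\P\{0\in\Cl_\infty,\ 0\mbox{ is not }(L,\eta L)\mbox{-spanning}\}\to0
\quad\mbox{as }L\to\infty.
\]
\end{Lemma}

\begin{proof}
Put $\rho=\eta L$. A piece with fewer than $k$ vertices is touched by a longer
open edge with probability at most $Ck/\rho$. So, by \eqref{split},
\[
\P\{0\in\Cl_\infty,\ |\Cl^\rho(0)|\le2L+1\}
\le Ck/\rho+e^{C/\eta}\,\P\{k\le|\Cl(0)|<\infty\}.
\]
Letting $L\to\infty$ and then $k\to\infty$ shows that the left side tends to
$0$.

Fix $m$ and put $\delta_m:=\P\{\Cl_\infty\cap[-m,m]=\emptyset\}$. Let $G^+$ be
the event that open edges of length at most $\rho$ inside $[-L,L]$ connect
$[-m,m]$ to $[L-\rho,L]$, and let $G^-$ be its mirror image. A piece with more
than $2L+1$ vertices leaves $[-L,L]$, hence
$\P\{G^+\cup G^-\}\ge1-\delta_m-o(1)$. By symmetry and Harris' inequality for
the complements, $\P\{G^\pm\}\ge1-\sqrt{\delta_m}-o(1)$.

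With probability tending to $1$, all finite clusters meeting $[-m,m]$ lie in
$(-L+\rho,L-\rho)$ and, by uniqueness, all vertices of
$\Cl_\infty\cap[-m,m]$ are connected inside $[-\rho/2,\rho/2]$. If in
addition $G^+$ and $G^-$ occur and $0\in\Cl_\infty$, then $0$ is
$(L,\rho)$-spanning. The upper limit of the probability in the lemma is
therefore at most $2\sqrt{\delta_m}$, and $\delta_m\to0$ as $m\to\infty$.
\end{proof}

An edge $\{y,y'\}$ {\it covers} $z$ if $y<z<y'$. Let $N_I(\rho,v)$ be the
number of pairs $(z,e)$ such that $e\subset I$ is an open edge of length at
most $\rho$ covering $z$, and $z$ and $e$ belong to two different clusters of
$I$, each of size at least $v$.

\begin{Lemma}\label{l:cover}
For every interval $I$ and all $\rho,v\ge1$,
\[
\E N_I(\rho,v)\le C|I|\sqrt{\rho/v}.
\]
\end{Lemma}

Inequality \eqref{ghost} below is a finite-volume form of the weighted
two-ghost inequality of Hutchcroft (2021), which goes back to Aizenman et
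al.\ (1987). We include its proof, following their argument.

\begin{proof}
Let $g(y,z)$ be the probability that $y$ and $z$ lie in different clusters of
$I$, each of size at least $v/2$. We first show that
\begin{equation}\label{ghost}
\sum_{y,z\in I,\ 0<|y-z|\le\rho}\frac{g(y,z)}{|y-z|}\le C|I|\sqrt{\rho/v}.
\end{equation}
Put $q_n:=p_n/(1-p_n)$, so that $c\le n^2q_n\le C$. For $e\subset I$ with
$|e|\le\rho$, let $X_e:=|e|q_{|e|}$ if $e$ is closed and $X_e:=-|e|$ if $e$ is
open. Then $\E X_e=0$ and $\E X_e^2=|e|^2q_{|e|}\le C$. For other edges let
$X_e:=0$. For $A\subset I$, let $h(A)$ be the sum of $X_e$ over the edges with
at least one end in $A$.

Colour the vertices green independently with probability $1/v$. Call a cluster
of $I$ green if it has a green vertex, and let $V$ be the union of the green
clusters. Whether $e$ touches $V$ does not depend on the state of $e$, hence
$\E h(V)=0$. The difference $\sum_{A\ {\rm green}}h(A)-h(V)$ equals the sum of
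$|e|q_{|e|}$ over the edges of length at most $\rho$ whose ends lie in two
different green clusters. A cluster of size at least $v/2$ is green with
probability at least $1-e^{-1/2}$, and any cluster $A$ is green with
probability at most $\min\{1,|A|/v\}$. So the left side of \eqref{ghost} is at
most
\[
C\,\E\sum_{A\ {\rm green}}h(A)
\le C\sum_{x\in I}\E\frac{|h(\Cl_I(x))|}{\max\{|\Cl_I(x)|,v\}}.
\]
Explore $\Cl_I(x)$ one vertex at a time, revealing all edges of $I$ at that
vertex. The sum $Z_t$ of the $X_e$ revealed in the first $t$ steps is a
martingale with $\E Z_t^2\le C\rho t$, and it stops at the value
$h(\Cl_I(x))$ at time $|\Cl_I(x)|$. By Doob's inequality, each expectation on
the right is at most
\[
\sum_{j\ge0}\frac{\E\max_{t\le2^jv}|Z_t|}{2^{j-1}v}\le C\sqrt{\rho/v},
\]
which proves \eqref{ghost}.

Now suppose that $(z,e)$ with $e=\{y,y'\}$ is counted in $N_I(\rho,v)$. Closing
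$e$ does not affect $\Cl_I(z)$ and leaves $y$ or $y'$ in a cluster of size at
least $v/2$. Thus the pair is counted with probability at most
$q_{|e|}(g(y,z)+g(y',z))$. For given $y$ and $z$, the sum of $q_{|e|}$ over the
edges at $y$ covering $z$ is at most $C/|y-z|$. It remains to apply
\eqref{ghost}.
\end{proof}

\begin{Lemma}\label{l:linear}
As $\delta\downarrow0$,
\[
\varphi(\delta):=\limsup_{L\to\infty}
\P\{0\in\Cl_\infty,\ |\Cl_{[-L,L]}(0)|<\delta L\}\to0.
\]
\end{Lemma}

\begin{proof}
Take $I=[-2L,2L]$ and let $S$ be the set of $(L,L/2)$-spanning vertices in
$\Cl_\infty\cap[-L,L]$. Let $v$ run over $1,2,4,\ldots$ By Lemma
\ref{l:cover},
\[
\E\sum_{v\le L}(v/L)^{3/4}N_I(4L,v)\le CL\sum_{v\le L}(v/L)^{1/4}\le CL.
\]
Fix $t>1$. By Markov's inequality, Lemma \ref{l:span} and \eqref{erg}, the
following two properties hold with probability at least $1-C/t-o(1)$:

(a) $N_I(4L,v)\le tL(L/v)^{3/4}$ for all $v\le L$;

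(b) every interval in $[-L,L]$ of length at least $L/2$ contains at least
$ML/4$ vertices of $S$.

Put $S_v:=\{x\in S:|\Cl_I(x)|<v\}$ and $B:=100t/M$. Choose
$\delta_0\le M/16$ with $B\delta_0^{1/4}\le M/16$. We claim that (a) and (b)
imply
\begin{equation}\label{boot}
|S_v|\le B(v/L)^{1/4}L\quad\mbox{for all }v\le\delta_0L.
\end{equation}
The set $S_1$ is empty. Suppose that \eqref{boot} holds for $v$ and that
$2v\le\delta_0L$. Let $A$ be a cluster of $I$ with $v\le|A|<2v$ containing
some $x\in S$. Since $x$ is spanning, every vertex of
$[x-L/2,x+L/2]\setminus A$ is covered by an open edge of $A$. By (b), at least
\[
ML/4-|S_v|-|A|\ge ML/8
\]
of these vertices lie in clusters of $I$ of size at least $v$. So $A$
contributes at least $ML/8$ pairs to $N_I(4L,v)$, and by (a) there are at most
$(8t/M)(L/v)^{3/4}$ such clusters. Therefore
\[
|S_{2v}|\le(B+16t/M)(v/L)^{1/4}L\le B(2v/L)^{1/4}L,
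\]
because $1.16<2^{1/4}$. This proves \eqref{boot}.

For $\delta\le\delta_0/2$, apply \eqref{boot} with $v\in[\delta L,2\delta L)$
and use Lemma \ref{l:span} once more. The average over $x\in[-L,L]$ of
$\P\{x\in\Cl_\infty,\ |\Cl_I(x)|<\delta L\}$ is then at most
$C/t+B(2\delta)^{1/4}+o(1)$. Since $I\subset[x-3L,x+3L]$, we get
$\varphi(\delta/3)\le C/t+B(2\delta)^{1/4}$. Let $\delta\downarrow0$ and then
$t\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:giant}.]
Let $0<\eta<\delta<1$. By Lemmas \ref{l:span} and \ref{l:linear}, on the event
$0\in\Cl_\infty$ the origin is $(L,\eta L)$-spanning and
$|\Cl_I(0)|\ge\delta L$, except with probability at most
$\varphi(\delta)+o(1)$. When both properties hold, every
$z\in(\Cl_\infty\cap I)\setminus\Cl_I(0)$ satisfies one of the following:

(i) $|z|>(1-\sqrt\delta)L$;

(ii) $|z|\le(1-\sqrt\delta)L$ and $|\Cl_I(z)|<\delta L$;

(iii) $z$ belongs to a pair counted in $N_I(\eta L,\delta L)$.\\
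For (ii) we apply Lemma \ref{l:linear} to the interval of radius
$\sqrt\delta L$ around $z$, and for (iii) we apply Lemma \ref{l:cover}. The
left side of \eqref{giant} is thus at most
\[
CL\bigl(\varphi(\delta)+\sqrt\delta+\varphi(\sqrt\delta)
+\sqrt{\eta/\delta}+o(1)\bigr).
\]
Letting $\eta\downarrow0$ and then $\delta\downarrow0$ gives \eqref{giant}.

For the second assertion, apply \eqref{giant} to each of the $2m+1$ central
vertices of $H$, with the largest interval in $H$ centred at that vertex. One
of these vertices lies in $\Cl_\infty$ with probability $1-\delta_m$, and $m$
is arbitrary.
\end{proof}

\section{Percolation density at the threshold}\label{sec:threshold}

Let $M>0$. We call the sequence $(p_n)$ {\it critical} if, for every
$\varepsilon\in(0,1)$, the thinned model with edge probabilities
$(1-\varepsilon)p_n$ has no infinite cluster.

\begin{Theorem}\label{thm:threshold}
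Let $M>0$. The sequence $(p_n)$ is critical if and only if $\beta M^2=1$.
\end{Theorem}

The `if' part is immediate from \eqref{AN}. The `only if' part is the
conjecture of Imbrie and Newman (1988). B\"aumler and Hutchcroft (2025) proved
an analogue on the hierarchical lattice and noted that the problem on $\Z$
remained open; we know of no earlier solution. Lemma \ref{l:renorm} below
adapts the renormalisation with overlapping blocks of Duminil-Copin et al.\
(2024). They start the induction by taking $p_1$ close to $1$, whereas we
start it by Theorem \ref{thm:giant}, and we keep track of the exponent.

First we need an upper bound for the density of the set
$U_k:=\{y:|\Cl(y)|\ge k\}$.

\begin{Lemma}\label{l:density}
For every $\varepsilon>0$ there exist $k$, $c$ and $C$ such that, for all
intervals $H$,
\[
\P\{|U_k\cap H|>(M+\varepsilon)|H|\}\le Ce^{-c|H|}.
\]
\end{Lemma}

\begin{proof}
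Choose $k$ with $\P\{0\in U_k\}\le M+\varepsilon/4$, and let $\rho$ be a fixed
integer. The event $|\Cl^\rho(y)|\ge k$ depends only on the edges inside
$[y-k\rho,y+k\rho]$. Apply Hoeffding's inequality in each residue class modulo
$2k\rho+1$. Except with exponentially small probability, this event occurs for
at most $(M+\varepsilon/2)|H|$ vertices $y\in H$.

Any other vertex of $U_k\cap H$ lies in a piece of size less than $k$ which is
touched, within distance $k\rho$ of $H$, by an open edge longer than $\rho$.
Each such edge accounts for at most $2k$ vertices. The number of open edges
longer than $\rho$ with an end that close to $H$ is a sum of independent
indicators with mean at most $C(|H|/\rho+k)$, where $C$ does not depend on
$\rho$. For $\rho$ large, Chernoff's bound shows that it exceeds
$\varepsilon|H|/(4k)$ with exponentially small probability.
\end{proof}

Take the $k$ corresponding to $\varepsilon=M/4$. Call an interval $H$
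{\it regular} if $3M|H|/4\ge k$ and $|U_k\cap H|\le5M|H|/4$; this fails with
probability at most $Ce^{-c|H|}$. Two connected sets, each with at least
$3M|H|/4$ vertices in a regular interval $H$, must intersect.

Call an interval of length $2L$ {\it $\theta$-good} if one of its clusters has
at least $\theta L$ vertices in each half. For $\theta=3M/4$ we simply call the
interval and the cluster {\it good}. The previous remark gives the following
{\it chain property}: if $I_0\subset I_1\subset\ldots$ are good regular
intervals, each a half of the next, then their good clusters are nested.

We realise the thinned model as a subgraph of the original one. The number $M$
and the notion of regularity always refer to the original model, so both
remarks apply to the thinned model too.

\begin{Lemma}\label{l:renorm}
Let $\kappa>1$ and $0<s<\kappa-1$. There exist $\varepsilon>0$ and $C$ such
that an interval of length $2L$ fails to be good with probability at most
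$CL^{-s}$, both for $(p_n)$ and for $((1-\varepsilon)p_n)$.
\end{Lemma}

\begin{proof}
Goodness is increasing and $s<\kappa-1$ is arbitrary, so it suffices to obtain
the bound $L^{-s+o(1)}$ in the thinned model. Choose $\beta'<\beta$,
$\theta_*\in(3M/4,M)$ and $\delta\in(0,1)$ such that
$\gamma:=\beta'\theta_*^2$ satisfies $(1-\delta)\gamma-1>s$. Let $u(L,\theta)$
be the probability that an interval of length $2L$ is not $\theta$-good in the
thinned model. Suppose that $\theta\ge\theta_*$, $3K^{-\delta}<1$ and
\begin{equation}\label{pn.lower}
(1-\varepsilon)p_n\ge\beta'/n^2\quad\mbox{for all }n\ge L.
\end{equation}
We show that then, with $u=u(L,\theta)$,
\begin{equation}\label{rec}
u\bigl(KL,\theta(1-3K^{-\delta})\bigr)
\le C_1K^{1-(1-\delta)\gamma}u+2K^2u^2+C_1Ke^{-cL},
\end{equation}
where $C_1$ and $c$ do not depend on $K$, $L$, $\theta$ or $\varepsilon$.

Divide an interval of length $2KL$ into $2K$ cells of length $L$. A union of
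two adjacent cells is a block, and a block is bad if it is not $\theta$-good.
The last two terms in \eqref{rec} bound the probability that two disjoint
blocks are bad or that some cell is not regular. Assume that neither happens.
A run of at least two cells containing no bad block then has a cluster with at
least $\theta L$ vertices in each of its cells. If no block is bad, we are
done.

Otherwise remove a bad block. The runs to its left and to its right contain no
bad block. Put $D:=\lceil K^{1-\delta}\rceil$. If one run has fewer than $D$
cells, the other misses at most $D+1\le3K^{1-\delta}$ cells, and its cluster
makes the whole interval $\theta(1-3K^{-\delta})$-good. If both runs have at
least $D$ cells, the same conclusion holds as soon as an open edge joins their
clusters. Condition on the edges inside the block and inside each run, and
select the two clusters by a fixed rule. By \eqref{pn.lower}, they are not
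joined with probability at most
\[
\exp\Bigl\{-\beta'\theta^2\sum_{i,j=1}^D\frac1{(i+j+2)^2}\Bigr\}
\le CD^{-\gamma}.
\]
There are fewer than $2K$ blocks, each bad with probability $u$, and
\eqref{rec} follows.

Now put
\[
K_j:=2^jK_0,\qquad L_{j+1}:=K_jL_j,\qquad
\theta_{j+1}:=\theta_j(1-3K_j^{-\delta}),
\]
with $\theta_0:=(\theta_*+M)/2$. Choose the integer $K_0$ so large that
$\theta_j\ge\theta_*$ for all $j$, that $K_0^s\ge2^{s+2}$, and that
$C_1K^{1-(1-\delta)\gamma}\le K^{-s}/3$ for $K\ge K_0$. Put
$b_0:=K_0^{-s-2}/6$ and $b_j:=b_0(L_0/L_j)^s$. Then $b_{j+1}=K_j^{-s}b_j$, and
$b_j\le K_j^{-s-2}/6$ for all $j$.

Next choose $L_0$ large. Since $K_j\le K_0L_j$, we can ensure that
$C_1K_je^{-cL_j}\le b_{j+1}/3$ for all $j$. We also ensure that
$n^2p_n\ge(\beta+\beta')/2$ for $n\ge L_0$. By Theorem \ref{thm:giant} and
\eqref{erg}, we can further ensure that $u(L_0,\theta_0)<b_0$ when
$\varepsilon=0$. This probability is a polynomial in $\varepsilon$. So we may
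finally choose $\varepsilon>0$ such that $u(L_0,\theta_0)\le b_0$ and
\eqref{pn.lower} holds for $L=L_0$.

If $u(L_j,\theta_j)\le b_j$, then each term on the right of \eqref{rec} is at
most $b_{j+1}/3$. By induction, $u(L_j,\theta_j)\le CL_j^{-s}$ for all $j$.

For a general large $L$, take $j$ with $L_{j+1}\le L<L_{j+2}$. Tile the
interval from its midpoint by cells of length $L_j$, which misses fewer than
$L/K_j$ vertices of each half. If all cells are regular and all blocks are
$\theta_j$-good, the interval is good, because $\theta_*(1-1/K_j)\ge3M/4$.
This fails with probability at most $CK_jK_{j+1}L_j^{-s}$. As $\log K_j=O(j)$
and $\log L_j\ge cj^2$, this bound equals $L^{-s+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}.]
If $\kappa=1$, then thinning makes $\beta M^2$ smaller than $1$, so the sequence
is critical by \eqref{AN}. Otherwise $\kappa>1$. Take $\varepsilon$ from Lemma
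\ref{l:renorm}. By the Borel--Cantelli lemma, a.s.\ all but finitely many of
the intervals $[0,2^j)$ are regular and are good in the thinned model. By the
chain property the thinned model has an infinite cluster.
\end{proof}

\section{Asymptotics for finite clusters}\label{sec:finite}

A finite cluster may reach a distant point through one long edge, or it may
occupy a long interval which is cut off from infinity at both ends. The two
terms in \eqref{IN} correspond to these two possibilities.

\begin{Theorem}\label{thm:finite}
Let $M>0$. Then
\begin{eqnarray}
\P\{n\le|\Cl(0)|<\infty\} &=& n^{-2(\kappa-1)+o(1)}
\quad\mbox{as }n\to\infty,\label{vol}\\
\tau(x) &=& x^{-\min\{2(\kappa-1),\,2\}+o(1)}
\quad\mbox{as }x\to\infty.\label{two}
\end{eqnarray}
\end{Theorem}

Besides the bound \eqref{IN}, Imbrie and Newman (1988) obtained estimates in
the opposite direction by an expansion, which identify the exponent in the
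limit $p_1\uparrow1$. The main content of Theorem \ref{thm:finite} is the upper
bounds at fixed parameters. We also prove the lower bounds, in pointwise form.
The idea used there, of closing only those edges whose two ends lie in large
clusters, is due to Aizenman and Newman (1986).

The upper bounds are trivial for $\kappa=1$. For $\kappa>1$ they rest on the
next lemma, whose second part is the exponential bound for the remainder.

\begin{Lemma}\label{l:capture}
Let $\kappa>1$ and $0<s<\kappa-1$.

{\rm(i)} The probability that a given interval of length $2L$ has a good
cluster which is not contained in $\Cl_\infty$ is at most $CL^{-2s}$.

{\rm(ii)} Partition $\Z$ into intervals of length $\ell$, a sufficiently large
power of $2$. The probability that $\Cl(0)$ meets at least $N$ of these
intervals and contains a good cluster of none of them is at most $e^{-cN}$,
where $c$ does not depend on the partition or on $N$.
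\end{Lemma}

\begin{proof}
(i) Let the interval be $[-L,L)$. All the intervals $[0,2^jL)$ and $[-2^jL,0)$,
$j\ge0$, are regular, except with probability $Ce^{-cL}$. If moreover
$[0,2^jL)$ is good for all $j\ge1$, then a good cluster of $[-L,L)$ meets that
of $[0,2L)$, and so lies in $\Cl_\infty$ by the chain property. The same holds
on the left. Hence some interval on the right and some interval on the left
must fail to be good. These two events are independent, and by Lemma
\ref{l:renorm} each has probability at most $CL^{-s}$.

(ii) Let $I$ be one of the intervals and $y\in I$. Repeated halving gives a
chain from an interval $I_0\ni y$ of fixed length $\ell_0$ up to $I$. For
$\ell_0$ large, all its members are good and regular with probability at least
$1/2$, and then $I_0$ meets a good cluster of $I$. The last event is
increasing. Intersecting it with the event that all edges of length $1$ in
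$I_0$ are open, we see that $y$ lies in a good cluster of $I$ with probability
at least $c_0:=p_1^{\ell_0}/2$.

Explore $\Cl(0)$ breadth first, processing a vertex by revealing all edges at
it. Just before the first vertex $y$ of an interval $I$ is processed, reveal
all edges inside $I$. None of them has been revealed earlier. So, given the
past, $y$ lies in a good cluster of $I$ with probability at least $c_0$. The
event in (ii) requires the first $N$ such trials to fail.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}.]
{\it Upper bound in \eqref{vol}.} Let $\kappa>1$ and $0<s<\kappa-1$. Let $\ell$
be the largest power of $2$ not exceeding $n/\log^2n$. Partition $\Z$ into
intervals of length $\ell$ with an independent uniform shift, and let $W$ be
the union of their good clusters. By Lemma \ref{l:capture}(ii),
\[
\P\{|\Cl(0)|\ge n,\ \Cl(0)\cap W=\emptyset\}\le e^{-c\log^2n}.
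\]
A cluster which meets $W$ contains at least $3M\ell/4$ vertices of $W$. Mass
transport with $f(y,z)=\I\{|\Cl(y)|<2n,\ z\in\Cl(y)\cap W\}$ and Lemma
\ref{l:capture}(i) give
\[
\frac{3M\ell}4\,\P\{|\Cl(0)|<2n,\ \Cl(0)\cap W\ne\emptyset\}
\le2n\,\P\{0\in W\setminus\Cl_\infty\}\le Cn\ell^{-2s}.
\]
So $\P\{n\le|\Cl(0)|<2n\}\le n^{-2s+o(1)}$. Summing over $n,2n,4n,\ldots$ and
recalling that $s$ is arbitrary, we obtain, for every $s\in(0,\kappa-1)$,
\begin{equation}\label{vol.upper}
\P\{n\le|\Cl(0)|<\infty\}\le Cn^{-2s}.
\end{equation}

{\it Upper bound in \eqref{two}.} Let $\rho$ be the largest power of $2$ not
exceeding $x/\log^2x$, and call the edges longer than $\rho$ jumps. Put
\[
\lambda_n:=2n\sum_{j>\rho}p_j\le Cn/\rho.
\]
Let $m:=c_1\rho$, where $c_1<3M/4$ is so small that $\lambda_{2m}\le1/2$. By
\eqref{vol.upper},
\begin{equation}\label{part1}
\P\{m\le|\Cl(0)|<\infty\}\le C\rho^{-2s}.
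\end{equation}
A cluster of size less than $m$ contains no good cluster of an interval of
length $\rho$. A piece of diameter at least $x/4$ meets at least $x/(4\rho)$
intervals of a partition into intervals of length $\rho$. By Lemma
\ref{l:capture}(ii),
\begin{equation}\label{part2}
\P\{|\Cl(0)|<m,\ {\rm diam}\,\Cl^\rho(0)\ge x/4\}\le e^{-c\log^2x},
\end{equation}
and the same holds for the cluster and the piece of $x$.

On the remaining part of $E_x$ there is a chain of distinct pieces
\[
\Cl^\rho(0)=A_0,\ A_1,\ \ldots,\ A_r=\Cl^\rho(x),\qquad r\ge1,
\]
all of size less than $m$, in which consecutive pieces are joined by open
jumps. For $n=1,2,4,\ldots$, say that a piece has type $n$ if its size lies in
$(n/2,n]$. Let $P_{r,n}$ be the probability that there is such a chain with $r$
jumps whose largest piece has type $n$; only $n\le2m$ can occur. By
\eqref{split} and \eqref{vol.upper}, for such $n$,
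\begin{equation}\label{pi}
\pi_n:=\P\{\Cl^\rho(0)\mbox{ has type }n\}\le Cn^{-2s}.
\end{equation}

Condition on the pieces. For distinct pieces $A$, $B$ of size at most $n$, let
$Q(A,B)$ be the sum of $p_{|e|}$ over the jumps between them, and put
$Q(A,B):=0$ otherwise. The matrix $Q$ is symmetric, its row sums are at most
$\lambda_n$, and its entries are at most $Cn^2/\rho^2$. Hence the entries of
$Q^j$ are at most $Cn^2\rho^{-2}\lambda_n^{j-1}$ for $j\ge1$. For $i<r$, the
conditional probability of a chain of pieces of size at most $n$ with $A_i$ of
type $n$ is therefore at most
\[
Cn^2\rho^{-2}\lambda_n^{r-i-1}\sum_{A\ {\rm of\ type}\ n}Q^i(\Cl^\rho(0),A).
\]
Write the last sum as a sum over $z\in A$ with weights $1/|A|$. By mass
transport its expectation equals
\[
\E\Bigl\{\frac1{|\Cl^\rho(0)|}\sum_zQ^i(\Cl^\rho(z),\Cl^\rho(0));\
\Cl^\rho(0)\mbox{ has type }n\Bigr\}\le2\lambda_n^i\pi_n.
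\]
The case $i=r$ is symmetric to $i=0$. We arrive at a bound which plays the part
of Kesten's bound for subexponential sums:
\begin{equation}\label{Kesten}
P_{r,n}\le C(r+1)\lambda_n^{r-1}\rho^{-2}n^{2-2s}.
\end{equation}
Its sum over $r\ge1$ and over the types $n\le2m$ is at most
$x^{-\min\{2s,2\}+o(1)}$. Together with \eqref{part1} and \eqref{part2}, this
gives the upper bound on letting $s\uparrow\kappa-1$.

{\it Lower bounds.} Now let only $M>0$. Since
$\tau(x)\ge\P\{\Cl(0)=\{0,x\}\}\ge c/x^2$, both lower bounds will follow from
\begin{equation}\label{lower}
\P\{x\in\Cl(0),\ Mx\le|\Cl(0)|<\infty\}\ge x^{2-2\kappa-o(1)}.
\end{equation}

Put $\psi(y):=\P\{0\in\Cl_{[0,2y]}(y)\}>0$. Fix $K\ge2$ and let
$y\le y'\le Ky$. With probability at least $M^2$, both $y$ and $y'$ lie in
$\Cl_\infty$. By \eqref{giant} and \eqref{erg}, on this event
$\Cl_{[0,2y]}(y)$ and $\Cl_{[0,2y']}(y')$ intersect, except with probability
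$o(1)$ as $y\to\infty$. By Harris' inequality, $\psi(y')\ge\psi(y)M^2/2$ for
large $y$. We iterate this bound and, as $K$ is arbitrary, get
$\psi(y)=y^{-o(1)}$. In the same way, with probability at least $M^2-o(1)$,
the clusters $\Cl_{[-x,x]}(0)$ and $\Cl_{[0,2x]}(x)$ intersect and the first
has at least $Mx$ vertices.

Let $a\in[-3x,-2x]$ and $b\in[3x,4x]$. The interval $[a,b]$ contains $[a,-a]$
and $[2x-b,b]$. So, by Harris' inequality, the event
\[
G:=\{a,b,x\in\Cl_{[a,b]}(0),\ |\Cl_{[a,b]}(0)|\ge Mx\}
\]
has probability at least $c\,\psi(-a)\psi(b-x)=x^{-o(1)}$, uniformly in $a$
and $b$.

Fix $\varepsilon\in(0,1)$, take $k$ from Lemma \ref{l:density}, and put
$\ell:=\lceil x^\varepsilon\rceil$. A {\it cut edge} is an edge with exactly
one end in $[a,b]$. Delete the cut edges. Call a component of what remains, and
each of its vertices, {\it heavy} if the component has at least $k$ vertices,
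and {\it light} otherwise. Let $G'$ be the event that $G$ occurs and every
interval of length $\ell$ in $[-6x,6x]$ has at most $(M+\varepsilon)\ell$ heavy
vertices. By Lemma \ref{l:density}, $\P\{G'\}\ge x^{-o(1)}$. This event does
not depend on the cut edges. Condition on the other edges, and assume that $G'$
occurs.

Let ${\mathcal E}$ consist of the cut edges which have two heavy ends or length
at most $\ell$. Give an edge of length $n$ the weight
$J_n:=-\log(1-p_n)\sim\beta/n^2$. The cut edges longer than $x$ have total
weight $O(1)$. For the others, divide each side of the point $a-1/2$ into cells
of length $\ell$, numbered $1,2,\ldots$ from that point. The edges between the
two first cells have total weight at most
$\sum_{n\le2\ell}nJ_n\sim\beta\varepsilon\log x$. For $i+j\ge3$, the edges of
${\mathcal E}$ between cells $i$ and $j$ on opposite sides have total weight at
most $(\beta+o(1))(M+\varepsilon)^2/(i+j-2)^2$. The same holds at $b+1/2$.
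Summing over $i,j\le\lceil x/\ell\rceil$, we see that all edges of
${\mathcal E}$ are closed with probability at least
\[
x^{-2\beta((M+\varepsilon)^2+\varepsilon)-o(1)}.
\]

Consider the cut edges outside ${\mathcal E}$, and let $w(y)$ be the sum of
$p_{|e|}$ over those at $y$. If $y$ is at distance $d$ from the other side of
the cut, then $w(y)\le C/\max\{\ell,d\}$. The probability that some light
component is touched by two open edges of this kind is therefore at most
\[
\sum_{A\ {\rm light}}\Bigl(\sum_{y\in A}w(y)\Bigr)^2
\le k\sum_yw(y)^2\le Ck/\ell.
\]
The expected number of open cut edges is $O(\log x)$. So, with probability at
least $1/2$ and independently of the edges of ${\mathcal E}$, at most
$\log^2x$ of these edges are open and no light component is touched by two of
them.

If this happens and ${\mathcal E}$ is closed, then $\Cl(0)$ consists of
$\Cl_{[a,b]}(0)$ and at most $\log^2x$ light components. Hence the event
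\[
F_{a,b}:=\{a,b,x\in\Cl(0),\ |\Cl(0)|\ge Mx,\
|\Cl(0)\setminus[a,b]|\le k\log^2x\}
\]
has probability at least $x^{-2\beta((M+\varepsilon)^2+\varepsilon)-o(1)}$. On
$F_{a,b}$ the cluster $\Cl(0)$ is finite, $a$ is among its $k\log^2x+1$
smallest elements, and $b$ is among its $k\log^2x+1$ largest. So at most
$(k\log^2x+1)^2$ of these events occur together. Summing over the $(x+1)^2$
pairs $(a,b)$ and letting $\varepsilon\downarrow0$, we obtain \eqref{lower}.
\end{proof}

It remains to say which of the two possibilities actually produces $E_x$. For
$x>2R$, let $D_R$ be the event that $\Cl(0)$ consists of a connected set
$A\subset[-R,R]$ containing $0$ and a connected set $B\subset[x-R,x+R]$
containing $x$, with exactly one open edge between them. Put
$\chi:=\E\{|\Cl(0)|;\ |\Cl(0)|<\infty\}$. The first part of the next theorem is
the {\it principle of a single big jump} for finite clusters.

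\begin{Theorem}\label{thm:jump}
{\rm(i)} If $\kappa>2$, then
\[
\tau(x)\sim\frac{\beta\chi^2}{x^2}\quad\mbox{as }x\to\infty,
\qquad\mbox{and}\qquad
\lim_{R\to\infty}\lim_{x\to\infty}\P\{D_R\mid E_x\}=1.
\]

{\rm(ii)} If $1<\kappa<2$, then, for every $\varepsilon\in(0,1)$,
\[
\P\{|\Cl(0)|>x^{1-\varepsilon}\mid E_x\}\to1\quad\mbox{as }x\to\infty.
\]
\end{Theorem}

In the subcritical phase, asymptotics of the form (i) were obtained by Aoun
(2021) for long-range random-cluster models.

\begin{proof}
(i) Take $1<s<\min\{\kappa-1,3/2\}$; by \eqref{vol.upper}, $\chi<\infty$. For
$A$ and $B$ as in the definition of $D_R$,
\[
\P\{\Cl(0)=A,\ \Cl(x)=B\}
=\frac{\P\{\Cl(0)=A\}\,\P\{\Cl(x)=B\}}{\prod_{y\in A,\,z\in B}(1-p_{z-y})}.
\]
Opening one edge between $A$ and $B$ multiplies this probability by
$(\beta+o(1))/x^2$. Summing over the edge and over $A$ and $B$, we get
\[
\P\{D_R\}\sim\beta\chi_R^2/x^2,\qquad
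\chi_R:=\E\{|\Cl(0)|;\ \Cl(0)\subset[-R,R]\}\uparrow\chi.
\]
So it suffices to show that $\limsup_xx^2\,\P\{E_x\setminus D_R\}\to0$ as
$R\to\infty$.

The bounds \eqref{part1} and \eqref{part2} are $o(x^{-2})$. By \eqref{Kesten},
the chains with at least two jumps contribute at most
$C\rho^{-3}\sum_nn^{3-2s}\le C\rho^{-2s}=o(x^{-2})$, the sum being over the
types $n\le2m$. There remains the event that $\Cl^\rho(0)$ and $\Cl^\rho(x)$
have sizes less than $m$ and diameters less than $x/4$, and are joined by an
open jump. Given such pieces, its probability is at most $Cx^{-2}Y_0Y_x$, where
$Y_y:=|\Cl^\rho(y)|\,\I\{|\Cl^\rho(y)|<m\}$.

Fix $q\in(2,2s)$. By \eqref{pi}, $\E Y_0^q$ is bounded in $x$. By
\eqref{split},
\[
\P\{Y_0>0,\ \Cl^\rho(0)\not\subset[-R,R]\}\le C\varepsilon_R,
\]
where $\varepsilon_R:=\P\{|\Cl(0)|<\infty,\ \Cl(0)\not\subset[-R,R]\}\to0$. By
H\"older's inequality, the case where one of the two pieces leaves the
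$R$-neighbourhood of $0$ or $x$, respectively, contributes at most
$Cx^{-2}\varepsilon_R^{1-2/q}$. In the other case $D_R$ occurs unless a second
open jump touches one of the pieces. For fixed $R$ this has probability
$O(x^{-2}\rho^{-1})$, and (i) follows.

(ii) Let $0<s<\kappa-1<1$. By \eqref{part2} and by \eqref{Kesten} summed over
the types $n\le2x^{1-\varepsilon}$,
\[
\P\{E_x,\ |\Cl(0)|\le x^{1-\varepsilon}\}
\le x^{-2s-\varepsilon(2-2s)+o(1)}.
\]
For $s$ close to $\kappa-1$ this is $o(\tau(x))$ by \eqref{two}.
\end{proof}

\section{Application to the phase diagram}\label{sec:family}

Fix positive numbers $j_n$ with $n^2j_n\to1$, and consider the family
\[
p_n=1-e^{-\beta j_n},\qquad\beta>0.
\]
Write $M(\beta)$ and $\kappa(\beta)$ for the quantities above, and put
$\beta_c:=\inf\{\beta:M(\beta)>0\}$. By the results quoted in the Introduction,
$1\le\beta_c<\infty$. The function $\kappa(\beta)$ increases strictly to
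infinity on $(\beta_c,\infty)$. Put
\[
\beta_1:=\sup\{\beta:\kappa(\beta)<3/2\},\qquad
\beta_2:=\sup\{\beta:\kappa(\beta)<2\}.
\]
Imbrie and Newman (1988) established an intermediate phase, with $M>0$ and slow
decay of $\tau$, for strong nearest-neighbour coupling. The next theorem shows
that this phase is present for every choice of the $j_n$, and it locates the
end of the phase in terms of $M$.

\begin{Theorem}
For every sequence $(j_n)$ as above,
\[
M(\beta_c)=\frac1{\sqrt{\beta_c}}
\qquad\mbox{and}\qquad\beta_c<\beta_1\le\beta_2<\infty.
\]
The mean $\chi$ is infinite for $\beta_c\le\beta<\beta_1$ and finite for
$\beta>\beta_1$. As $x\to\infty$,
\begin{eqnarray*}
\tau(x) &=& x^{-2(\beta M(\beta)^2-1)+o(1)}
\quad\mbox{for }\beta_c\le\beta<\beta_2,\\
\tau(x) &\sim& \beta\chi^2/x^2\quad\mbox{for }\beta>\beta_2.
\end{eqnarray*}
\end{Theorem}

\begin{proof}
Raising $\beta$ by $h$ increases $\P\{|\Cl(0)|\ge k\}$ by at most
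$2kh\sum_nj_n$. So $M(\beta)$ is an infimum of continuous nondecreasing
functions, and hence is right continuous. By \eqref{AN},
$\kappa(\beta_c)\ge1$. By concavity,
\[
(1-\varepsilon)(1-e^{-\beta_cj_n})\le1-e^{-(1-\varepsilon)\beta_cj_n},
\]
so the sequence $(p_n)$ at $\beta_c$ is critical. Theorem \ref{thm:threshold}
gives $\kappa(\beta_c)=1$, and right continuity gives $\beta_1>\beta_c$. The
remaining assertions follow from Theorems \ref{thm:finite} and \ref{thm:jump},
since $\chi=\sum_{n\ge1}\P\{n\le|\Cl(0)|<\infty\}$.
\end{proof}

\section*{\centering\small References}

\begin{enumerate}\itemsep=0pt
\small

\item Aizenman, M., Kesten, H., and Newman, C. M. (1987).
Uniqueness of the infinite cluster and continuity of connectivity functions
for short and long range percolation.
{\it Comm. Math. Phys.} {\bf 111}, 505--531.

\item Aizenman, M. and Newman, C. M. (1986).
Discontinuity of the percolation density in one dimensional $1/|x-y|^2$
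percolation models.
{\it Comm. Math. Phys.} {\bf 107}, 611--647.

\item Anderson, P. W., Yuval, G., and Hamann, D. R. (1970).
Exact results in the Kondo problem. II.
{\it Phys. Rev. B} {\bf 1}, 4464--4473.

\item Aoun, Y. (2021).
Sharp asymptotics of correlation functions in the subcritical long-range
random-cluster and Potts models.
{\it Electron. Commun. Probab.} {\bf 26}.

\item B\"aumler, J. and Hutchcroft, T. (2025).
A discontinuous percolation phase transition on the hierarchical lattice.
{\it arXiv preprint}.

\item Berger, N. (2002).
Transience, recurrence and critical behavior for long-range percolation.
{\it Comm. Math. Phys.} {\bf 226}, 531--558.

\item Biskup, M. (2004).
On the scaling of the chemical distance in long-range percolation models.
{\it Ann. Probab.} {\bf 32}, 2938--2977.

\item Duminil-Copin, H., Garban, C., and Tassion, V. (2024).
Long-range models in 1D revisited.
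{\it Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf 60}, 232--241.

\item Hutchcroft, T. (2021).
Power-law bounds for critical long-range percolation below the upper-critical
dimension.
{\it Probab. Theory Related Fields} {\bf 181}, 533--570.

\item Imbrie, J. Z. and Newman, C. M. (1988).
An intermediate phase with slow decay of correlations in one dimensional
$1/|x-y|^2$ percolation, Ising and Potts models.
{\it Comm. Math. Phys.} {\bf 118}, 303--336.

\item Korshunov, D. (2018).
On subexponential tails for the maxima of negatively driven compound renewal
and L\'evy processes.
{\it Stochastic Process. Appl.} {\bf 128}, 1316--1332.

\item Newman, C. M. and Schulman, L. S. (1986).
One dimensional $1/|j-i|^s$ percolation models: the existence of a transition
for $s\le2$.
{\it Comm. Math. Phys.} {\bf 104}, 547--571.

\item Thouless, D. J. (1969).
Long-range order in one-dimensional Ising systems.
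{\it Phys. Rev.} {\bf 187}, 732--733.

\end{enumerate}

\end{document}
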